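\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title[Sharp thresholds for arbitrary nonlinearities]{Convergence, Sharp Thresholds and Spreading Speeds for Arbitrary Nonlinearities in High Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $u_t=\Delta u+f(u)$ in dimension $N\ge2$, with a Stefan free boundary or on the whole space. The data are nonnegative and compactly supported, with no symmetry, and $f$ is any locally Lipschitz function with $f(0)=0$. We prove that any two distinct ordered bounded solutions are separated by a constant as $t\to\infty$. Consequently, along every increasing family of data, all but countably many bounded solutions converge to a zero of $f$. The threshold between vanishing and spreading is always sharp. So are the thresholds between all higher levels, under a mild condition that is needed only when $N=2$. Finally, a spreading free boundary always has an asymptotic speed, given by a semi-wave.
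\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge 2$. This paper is concerned with the free boundary problem
\begin{equation}\label{p}
\left\{\begin{array}{ll}
u_t=\Delta u+f(u), & x\in\Omega(t),\ t>0,\\
u=0,\quad u_t=\mu|\nabla u|^2, & x\in\partial\Omega(t),\ t>0,\\
u(0,\cdot)=u_0,\quad \Omega(0)=\{u_0>0\},&
\end{array}\right.
\end{equation}
where $\Omega(t)=\{x:u(t,x)>0\}$ and $u_0$ belongs to
\[
\mathscr X:=\{\phi\in C_c(\R^N):\ \phi\ge0,\ \phi\not\equiv0\}.
\]
The only standing assumption on the nonlinearity is that
\begin{equation}\label{f}
f:[0,\infty)\to\R\ \mbox{ is locally Lipschitz and }\ f(0)=0 .
\end{equation}
Since the free boundary may become singular, we extend $u$ by zero and use the weak formulation
\begin{equation}\label{weak}
(u+\lambda\chi)_t=\Delta u+f(u)\ \mbox{ in }(0,\infty)\times\R^N,\qquad \chi:={\bf 1}_{\{u>0\}},\quad\lambda:=1/\mu .
\end{equation}
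We allow $\mu=\infty$, in which case \eqref{weak} is the Cauchy problem.

Problem \eqref{p} was proposed by Du and Lin \cite{DuLin} as a model of biological invasion. For $N=1$, Du and Lou \cite{DL} proved that bounded solutions approach stationary solutions for every $f\in C^1$ with $f(0)=0$; see also \cite{DLZ1}. For monostable, bistable and combustion nonlinearities they found a sharp threshold between vanishing and spreading, and determined the spreading speed by semi-waves. The corresponding threshold and convergence results for the Cauchy problem are due to Zlato\v s \cite{Zla} and Du and Matano \cite{DM}. These convergence theorems rest on counting zeros, which is not possible for nonradial solutions.

For $N\ge2$, the results known to us all impose some structure on $f$. For the Cauchy problem, bounded solutions converge if $f'$ is H\"older continuous and certain zeros of $f$ are nondegenerate (Du and Pol\'a\v cik \cite{DP}, following \cite{BJP}). Sharp thresholds were obtained by Pol\'a\v cik \cite{P} in the bistable case, and studied by Muratov and Zhong \cite{MZ} for the three classical types and radially decreasing data. See \cite{Zh} for radial solutions with degenerate diffusion. For \eqref{p}, the theory of weak solutions and the logistic case are in \cite{DG,DMW}, and radial solutions are treated in \cite{DLZ2}. For the three classical types, the position of a spreading front is now known up to $o(1)$ \cite{DMZ,LZ}. A class of multistable nonlinearities is considered in \cite{KMY}, and the speeds of invading solutions of the general multistable Cauchy problem are found in \cite{Ro}.

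Our purpose is to show that the threshold picture needs no structure on $f$. The zeros of $f$ may be degenerate, may accumulate and may fill intervals, and nothing is assumed about the stationary solutions. For a bounded solution $u$ (always understood to be global), put
\[
M(u):=\limsup_{t\to\infty}\max_{\R^N}u(t,\cdot),\qquad
m(u):=\lim_{r\to\infty}\liminf_{t\to\infty}\min_{|x|\le r}u(t,x).
\]
Clearly $m(u)\le M(u)$, and equality implies that $u$ converges to this constant locally uniformly. We write $(\mu,u_0)\prec(\tilde\mu,\tilde u_0)$ if $\mu\le\tilde\mu$, $u_0\le\tilde u_0$ and the two pairs are different. Our main result is the following.

\begin{thm}[Separation]\label{thm:sep}
Assume \eqref{f}. Let $u,\tilde u$ be the solutions corresponding to $(\mu,u_0)\prec(\tilde\mu,\tilde u_0)$, where $\mu,\tilde\mu\in(0,\infty]$ and $u_0,\tilde u_0\in\mathscr X$. If $\tilde u$ is bounded, then $f$ has a zero $\theta$ such that
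\[
M(u)\le\theta\le m(\tilde u).
\]
\end{thm}

Thus an arbitrarily small increase of the data lifts the solution, on every compact set, to the largest height that the original solution keeps approaching anywhere.

By an \emph{increasing family} we mean a family of bounded solutions $u_\sigma$, with $\sigma$ in an open interval $I$, whose parameters satisfy $(\mu_\sigma,u_{0,\sigma})\prec(\mu_{\sigma'},u_{0,\sigma'})$ for $\sigma<\sigma'$. Examples are $u_0=\sigma\phi$, as in \cite{DL}, and $\mu=\sigma$, as in \cite{DuLin}. Boundedness is automatic if $f(u)\le0$ for large $u$.

\begin{thm}[Convergence]\label{thm:conv}
Assume \eqref{f}. In any increasing family, $u_\sigma(t,\cdot)$ converges locally uniformly to a zero of $f$ as $t\to\infty$, except for at most countably many $\sigma$.
\end{thm}

These two theorems resemble the limit set dichotomy and the generic convergence theorem for monotone semiflows \cite{H}. That theory does not apply here: spreading orbits are not precompact in the uniform topology, and the order cone has empty interior in the locally uniform one.

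To identify the limits, let
\[
F(s):=\int_0^sf,\qquad \Gamma(\theta):=\mbox{the smallest maximum point of $F$ on }[0,\theta].
\]
The function $\Gamma$ is nondecreasing. We call
\[
\gamma(u):=\Gamma(m(u))
\]
the \emph{invaded level} of $u$. It is a zero of $f$, and every lower level advances at least linearly in time (Lemma \ref{lem:linear}). We say that \emph{spreading} happens if $\gamma(u)>0$, and that \emph{vanishing} happens if $M(u)=0$. For one statement in the plane we use the condition
\begin{equation}\label{H}
\begin{array}{l}
\mbox{if $f\equiv0$ on $[\alpha,\beta]$ with $0<\alpha<\beta$, then}\\
\mbox{$f$ does not change sign in $(\alpha-\delta,\alpha)$ for some $\delta>0$.}
\end{array}
\end{equation}
It holds if $f$ has no interval of zeros, and also if $f$ changes sign finitely often.

\begin{thm}[Sharp thresholds]\label{thm:sharp}
Assume \eqref{f}, and let $u_\sigma$ be an increasing family.
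\begin{itemize}
\item[\rm(i)] There is $\sigma^*\in[\inf I,\sup I]$ such that vanishing happens for $\sigma<\sigma^*$ and spreading happens for $\sigma>\sigma^*$.
\item[\rm(ii)] If $N\ge3$, or if \eqref{H} holds, then
\[
\gamma(u_\sigma)\le m(u_\sigma)\le M(u_\sigma)\le\gamma(u_{\sigma'})\quad\mbox{for }\sigma<\sigma'.
\]
In particular $u_\sigma\to\gamma(u_\sigma)$ locally uniformly, unless the nondecreasing function $\sigma\mapsto\gamma(u_\sigma)$ has a jump at $\sigma$.
\end{itemize}
\end{thm}

\begin{remark}
In case (ii), the number of exceptional $\sigma$ is at most the number of positive zeros $\theta$ of $f$ with $\Gamma(\theta)=\theta$. For each of the three classical types this number is one. No condition on $f'(0)$, and no monotonicity near the ignition temperature, is required.
\end{remark}

Now let $\mu<\infty$. Following \cite{DL}, a \emph{semi-wave} with speed $c>0$ and height $p$ is a solution of
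\begin{equation}\label{sw}
q''-cq'+f(q)=0,\ \ q'>0\ \mbox{ on }[0,\infty),\qquad q(0)=0,\ \ \mu q'(0)=c,\ \ q(\infty)=p .
\end{equation}
The next theorem covers every bounded solution, including those at a threshold.

\begin{thm}[Spreading speed]\label{thm:speed}
Assume \eqref{f} and $\mu<\infty$, and let $u$ be a bounded solution.
\begin{itemize}
\item[\rm(i)] If $\gamma(u)>0$, then among the semi-waves of height at most $\gamma(u)$ there is a fastest one. If $c^*$ is its speed and $p$ its height, then for every small $\varepsilon>0$
\[
B_{(c^*-\varepsilon)t}\subset\Omega(t)\subset B_{(c^*+\varepsilon)t}\ \mbox{ for large }t,\qquad
\liminf_{t\to\infty}\min_{|x|\le(c^*-\varepsilon)t}u(t,x)\ge p .
\]
\item[\rm(ii)] If $\gamma(u)=0$, then the diameter of $\Omega(t)$ is $O(t^{3/(N+2)})$.
\end{itemize}
\end{thm}

\begin{remark}
At the exceptional values of $\sigma$ we show that all limit profiles are stationary, but we do not prove convergence to a single one. We also do not know whether \eqref{H} can be dropped from Theorem \ref{thm:sharp}(ii) when $N=2$. Our notion of vanishing does not require $\Omega(t)$ to stay bounded; for general $f$ this can fail even when $N=1$ \cite{FS}.
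\end{remark}

The paper is organized as follows. Section 2 collects basic properties of solutions and of the invaded level. Sections 3 and 4 contain the two main ingredients. In section 3 we subtract from the energy of $u$ the least energy of a function lying below $u$. The difference is nonincreasing and stays nonnegative even while $u$ spreads. In section 4 we show that the length of the vector formed by all translational and rotational derivatives of $u$ is a strict lower solution of the linearized equation, with a gain of order $|x|^{-2}$ that does not depend on $f$. This takes the place of nondegeneracy. Theorems \ref{thm:sep}--\ref{thm:sharp} are proved in section 5, and Theorem \ref{thm:speed} in section 6.

\section{Some basic results}

We modify $f$ above the range of the given bounded solutions so that it has a global Lipschitz constant $L>0$, and set $f=0$ on $(-\infty,0)$. We write $B_r=\{|x|<r\}$, and $\|\cdot\|$ for the norm of $L^2(\R^N)$. For scalars, $\wedge$ and $\vee$ denote minimum and maximum. For vectors, $x\wedge y=(x_iy_j-x_jy_i)_{i<j}$.

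We use the following standard facts about the enthalpy equation \eqref{weak}; see \cite{Fr,DG,DMW}, and \cite{DiB} for the continuity.

\smallskip
\noindent{\bf (P1)} For $u_0\in\mathscr X$ there is a unique weak solution. It is continuous, it is classical in $\{u>0\}$, $u+\lambda\chi\in C([0,\infty);L^1)$, and $\nabla u\in L^2((0,T)\times\R^N)$ for all $T$. If $\mu<\infty$, the sets $\Omega(t)$ are bounded and nondecreasing. A bounded solution is uniformly continuous on $[1,\infty)\times\R^N$.

\smallskip
\noindent{\bf (P2)} Bounded continuous weak lower and upper solutions of \eqref{weak}, in $\R^N$ or in a half-space, are ordered if they are ordered on the parabolic boundary. Since $\chi_t\ge0$, a solution is a lower solution for any larger $\mu$.

\smallskip
The construction by regularization and the duality proof of (P2) use no regularity of $\Omega(0)$. They produce a function $0\le\chi\le1$ which equals $1$ on $\{u>0\}$, and $w:=\int_0^tu\,ds$ satisfies
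\begin{equation}\label{w}
w_t-\Delta w=u_0+\lambda{\bf 1}_{\{u_0>0\}}-\lambda\chi+\int_0^tf(u)\,ds .
\end{equation}
Positivity persists, so $\{w=0\}=\{u=0\}$ for $t>0$. Evaluating \eqref{w} almost everywhere on this set gives $\lambda\chi=0$ there. Thus $\chi$ is as in \eqref{weak}, and a solution can be restarted at any time.

In the rest of this section and in section 3, $u$ is a bounded solution with ${\rm supp}\,u_0\subset B_R$, $R\ge1$, and we write $M,m,\gamma$ for $M(u),m(u),\gamma(u)$. The first lemma is the usual reflection argument (compare \cite{DMW}).

\begin{lem}\label{lem:refl}
If $|e|=1$ and $x\cdot e\ge R$, then $u(t,x+se)$ is nonincreasing in $s\ge0$. In particular $u(t,\cdot)$ attains its maximum in $\overline B_R$. Moreover,
\begin{gather}
u(t,y)\le u(t,x)\quad\mbox{if }|y|\ge|x|+2R,\label{mono}\\
|x\wedge\nabla u|\le R|\nabla u|\quad\mbox{in }\{u>0\}.\label{rot}
\end{gather}
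\end{lem}

\begin{proof}
For $l\ge R$, compare $u$ in $\{x\cdot e>l\}$ with its reflection in $\{x\cdot e=l\}$. By (P2), $u(t,y)\le u(t,x)$ whenever $|y|^2-|x|^2\ge2R|y-x|$. This gives everything except \eqref{rot}. If \eqref{rot} fails at $x$, there is a unit vector $e\perp\nabla u$ with $x\cdot e>R$. Tilting $e$ slightly towards $\nabla u$ contradicts $\partial_eu\le0$.
\end{proof}

\begin{lem}\label{lem:range}
If $M>0$, then every ball is contained in $\Omega(t)$ for large $t$.
\end{lem}

\begin{proof}
Otherwise $\mu<\infty$ and, by \eqref{mono}, $\Omega(t)$ stays in a fixed ball. With $k^2=L+1$,
\[
\frac d{dt}\int(u+\lambda\chi)e^{kx_1}dx\ge\int ue^{kx_1}dx ,
\]
so $u\in L^1((0,\infty)\times\R^N)$. As $u_t\le\Delta u+Lu$, it follows that $M=0$.
\end{proof}

Hence, if $M>0$, every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+t,x)$ converges in $C^{1,2}_{loc}$ to an entire solution $U$ of $U_t=\Delta U+f(U)$, with $m\le U\le M$. We call $U(0,\cdot)$ a \emph{limit profile} of $u$.

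For $0\le w\in H^1(\R^N)$ define
\[
E(w):=\int\Big(\frac12|\nabla w|^2-F(w)\Big)dx,\qquad E_*(w):=\inf\{E(v):\ 0\le v\le w\wedge\gamma\}.
\]
Note that $E_*(w)\ge-\frac L2\|w\|^2$.

\begin{lem}\label{lem:min}
{\rm(i)} $E(u(t))\ge E_*(u(t))$ whenever $u(t)\in H^1$.

{\rm(ii)} If some limit profile of $u$ is everywhere $\ge\theta$, then $\Gamma(\theta)\le\gamma$.
\end{lem}

\begin{proof}
Let $B$ be a ball, and let $h$ be continuous on $\overline B$ with $0\le h\le u(t_0,\cdot)$. Let $v$ minimize $E$ over $\{v\in H_0^1(B):v\le h\}$. Then $v\ge0$, and by the theory of the obstacle problem \cite{KS}, its extension by zero is continuous and satisfies $\Delta v+f(v)\ge0$ in $\R^N$. We claim that
\begin{equation}\label{vm}
v\le m,\quad\mbox{and hence}\quad F(v)\le F(\gamma).
\end{equation}
Assume $v\not\equiv0$. The solution starting from $v$ is nondecreasing in $t$ and lies below $u(t_0+t,\cdot)$. Its enthalpy converges monotonically, so it tends to a solution $v_\infty\ge v$ of $\Delta v_\infty+f(v_\infty)=0$ in $\R^N$. The convergence is locally uniform by Dini's theorem, and $v_\infty>0$. The set of $y$ with $v(\cdot+y)\le v_\infty$ is closed. It is also open, by the strong maximum principle and the compactness of ${\rm supp}\,v$. Thus $v_\infty\ge\max v$, which proves \eqref{vm}.

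For (i), take $h=u(t)$ and $B\supset{\rm supp}\,(u(t)-\delta)_+$. By \eqref{vm},
\[
E_*(u(t))\le E(v\wedge\gamma)\le E(v)\le E((u(t)-\delta)_+),
\]
and we let $\delta\to0$. For (ii), we may take $h\equiv s\in[0,\theta)$ and $B=B_r$ with any $r\ge1$. Then
$-F(\gamma)|B_r|\le E(v)\le-F(s)|B_r|+Cr^{N-1}$.
So $F\le F(\gamma)$ on $[0,\theta]$, which implies $\Gamma(\theta)\le\gamma$.
\end{proof}

By a \emph{finite wave} with speed $c>0$ and height $b$ we mean a solution of $q''-cq'+f(q)=0$ on an interval $[0,Z]$ with
\[
q(0)=0,\quad q'(0)\ge\lambda c,\quad q'>0\mbox{ on }[0,Z),\quad q'(Z)=0,\quad q(Z)=b .
\]
Then $f(b)=-q''(Z)\ge0$. We use such waves as in \cite{AW,DL}.

\begin{lem}\label{lem:linear}
{\rm(i)} If there is a finite wave with speed $c$ and height $b<\gamma$, then for each $c'\in(0,c)$ we have $u\ge b$ in $B_{c't}$ for large $t$.

{\rm(ii)} For each $\ell<\gamma$ there is $c>0$ such that $u\ge\ell$ in $B_{ct}$ for large $t$.

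{\rm(iii)} $f(\gamma)=0$.
\end{lem}

\begin{proof}
(i) Extend $q$ by $0$ to the left and by $b$ to the right. Let $c'<c''<c$ and $r_0=(N-1)/(c-c'')$. The function $v=q(r_0+Z+c''t-|x|)$ satisfies
\[
v_t-\Delta v-f(v)=\Big(c''-c+\frac{N-1}{|x|}\Big)q'\le0\quad\mbox{where }0<v<b .
\]
Since $f(b)\ge0$ and $\lambda c''\le q'(0)$, it is a lower solution. As $b<m$, we have $v(0,\cdot)\le u(t_0,\cdot)$ for some $t_0$, and (i) follows.

(ii) We may assume $\ell\ge0$. Choose a regular value of $F$ strictly between $\max_{[0,\ell]}F$ and $F(\gamma)$, and let $b$ be the first point where $F$ takes it. Then $\ell<b<\gamma$, $f(b)>0$ and $F<F(b)$ on $[0,b)$. For $c=0$, the backward trajectory from $(q,q')=(b,0)$ reaches $q=0$ in finite time with $q'>0$. By continuous dependence it gives a finite wave for small $c>0$.

(iii) This is clear unless $\gamma=m>0$. In that case $f(\gamma)\ge0$. If $f(\gamma)>0$, comparison with the ordinary differential equation on $[-1,0]$ shows that all limit profiles are $\ge m+\delta$ for a fixed $\delta>0$. This contradicts the definition of $m$.
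\end{proof}

\section{Energy estimates and a condition for convergence}

\subsection{Dissipation above the invaded level}
The energy of a spreading solution is not bounded below. We use instead
\[
\E(w):=E(w)-E_*(w),
\]
and we put $W(s):=F(\gamma)-F(s)$. The proof below rests on the identity $E(v\vee w)+E(v\wedge w)=E(v)+E(w)$, which also underlies the Lewy--Stampacchia inequality for obstacle problems.

\begin{prop}\label{prop:energy}
There is $C>0$ such that
\begin{gather}
\int_1^\infty\|\partial_t(u-\gamma)_+\|^2dt\le C,\label{diss}\\
\int_{\{u(t)>\gamma\}}\Big(\frac12|\nabla u|^2+W(u)\Big)dx\le C\quad\mbox{for all }t\ge1.\label{en}
\end{gather}
\end{prop}

\begin{proof}
For small $\tau>0$ let $\bar u(t):=\tau^{-1}\int_{t-\tau}^tu\,ds$. This is a $C^1$ function of $t$ with values in $L^2$, and by \eqref{weak},
\[
g:=\Delta\bar u+f(\bar u)=\bar u_t+\lambda\frac{\chi(t)-\chi(t-\tau)}\tau+\rho,\qquad
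\rho:=f(\bar u)-\frac1\tau\int_{t-\tau}^tf(u)\,ds .
\]
Here $\|\rho\|\to0$ as $\tau\to0$, locally uniformly in $t$. Where $\chi(t)\ne\chi(t-\tau)$ we have $u(t-\tau)=0$, and so $\bar u_t\ge0$. Therefore
\begin{equation}\label{g}
g\,\bar u_t\ge\tfrac12\bar u_t^2-\tfrac12\rho^2 .
\end{equation}

Let $h>0$, $w=\bar u(t-h)$, $w'=\bar u(t)$, and let $v\in H^1$ satisfy $0\le v\le w'\wedge\gamma$. Put
\[
d:=w'-v\vee w=(w'-w)\wedge(w'-v).
\]
Since $w'-v\ge0$, we have $d=\vartheta(w'-w)$ with $0\le\vartheta\le1$, and $\vartheta=1$ on $\{w>\gamma\}$. The function $v\wedge w$ is admissible for $E_*(w)$. Hence
\begin{align*}
\E(w)&\ge E(w)-E(v\wedge w)=E(w'-d)-E(v)\\
&\ge E(w')-E(v)+\int g(t)\,d\,dx-\frac L2\|d\|^2 .
\end{align*}
Now $w'-w=h\bar u_t+o(h)$ in $L^2$. Using \eqref{g} and then taking the supremum over $v$, we get
\[
\E(\bar u(t-h))-\E(\bar u(t))\ge\frac h2\big(D(t-h)-\|\rho(t)\|^2\big)-o(h),\qquad
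D(t):=\int_{\{\bar u(t)>\gamma\}}\bar u_t^2\,dx,
\]
locally uniformly in $t$. The function $D$ is lower semicontinuous. Summing over a partition of $[s,t]$ and applying Fatou's lemma, we find
\[
\E(\bar u(t))+\frac12\int_s^t\|\partial_t(\bar u-\gamma)_+\|^2\le\E(\bar u(s))+\frac12\int_s^t\|\rho\|^2 .
\]

Let $s\in(0,1)$ and $t>1$ be Lebesgue points of $u$ as an $H^1$-valued function, and let $\tau\to0$. The upper limit of the right-hand side is at most $C:=E(u(s))+\frac L2\|u(s)\|^2$. If $v$ is admissible for $E_*(u(t))$, then $v\wedge\bar u(t)\to v$ in $H^1$. Hence $\liminf\E(\bar u(t))\ge\E(u(t))$, and
\[
\E(u(t))+\frac12\int_1^t\|\partial_t(u-\gamma)_+\|^2\le C .
\]
By Lemma \ref{lem:min}(i), $\E(u(t))\ge0$, which gives \eqref{diss}. Also $\E(u)\ge E(u)-E(u\wedge\gamma)$. This gives \eqref{en} for almost all $t$, and then for all $t\ge1$ by lower semicontinuity.
\end{proof}

We note two consequences of \eqref{diss}. First, the entire solutions $U$ of section 2 satisfy $U\ge\gamma$ and $\partial_t(U-\gamma)_+=0$. Thus \emph{every limit profile is a stationary solution}. Second, $\|(u(t)-\gamma)_+\|^2=o(t)$, so that by \eqref{mono}
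\begin{equation}\label{decay}
\sup_{|x|>2R}\ (|x|-2R)^N\big(u(t,x)-\gamma\big)_+^2=o(t)\quad\mbox{as }t\to\infty .
\end{equation}

\subsection{A condition for convergence}

\begin{prop}\label{prop:const}
If $\Gamma(M)=\gamma$, then $u\to M$ locally uniformly and $f(M)=0$. Moreover, either $M=\gamma$, or else $N=2$ and $f\equiv0$ on $[\gamma,M]$.
\end{prop}

\begin{proof}
We may assume $M>\gamma$. The hypothesis says that $W\ge0$ on $[0,M]$.

{\it Step 1. Convergence.} Suppose that a limit profile $\varphi=\lim u(t_n,\cdot)$ is not constant. Then $\varphi<M$ somewhere, and by \eqref{mono} $u(t_n,\cdot)<M$ outside a fixed ball for large $n$. There $W(u(t_n,\cdot))\ge0$, so \eqref{en} shows that $|\nabla\varphi|^2$ and $W(\varphi)$ are integrable. The Pohozaev identity
\[
\frac{N-2}2\int|\nabla\varphi|^2+N\int W(\varphi)=0
\]
gives $W(\varphi)\equiv0$. Then $f$ vanishes on the range of $\varphi$. So $\varphi$ is bounded and harmonic, a contradiction.

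All limit profiles are therefore zeros of $f$. By Lemma \ref{lem:refl} they are the limit points of $\max u(t,\cdot)$, so they fill an interval $[M',M]$. If $M'<M$, a constant in $(M',M)$ is an upper solution lying above $u$ at some time, which is absurd. Hence $u\to M$.

If $W(M)>0$, then $W(u)\ge0$ for large $t$, and the integral in \eqref{en} tends to infinity. So $W(M)=0$.

{\it Step 2. A lower bound for the energy of the top part.} Fix $\ell$ with $(\gamma+M)/2<\ell<M$. Below, $C$ does not depend on $\ell$ or $n$. By (P1) and interior estimates, $|\nabla u|\le C$ on $\{u\ge\ell,\ t\ge2\}$. Let
\[
r(t):=\sup\{r:\ u(t,\cdot)>\ell\mbox{ in }B_r\},
\]
so that $r(t)\to\infty$. Choose $t_n\ge n$ with $r_n:=r(t_n)\le1+\inf_{t\ge n}r(t)$. Put $B=B_{r_n-1}$ and $B'=B_{r_n+2R}$. Then $u>\ell$ in $B$ for all $t\ge t_n$, and $u(t_n,\cdot)\le\ell$ outside $B'$.

Let $v$ minimize $J(v):=\int_B(\frac12|\nabla v|^2+W(v))$ over all $v\in\ell+H_0^1(B)$ with $v\le u(t_n,\cdot)$. It is a stationary lower solution in $B$, so $v\le u(t,\cdot)$ in $B$ for all $t\ge t_n$. Hence $v\le M$, and $\min J\ge0$.

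Let $\hat u=u(t_n,\cdot)\vee\ell$, $A=\int|\nabla\hat u|^2$, $P=\int_{B'}W(\hat u)$ and $\kappa=(r_n-1)/(r_n+2R)$. By Lemma \ref{lem:refl}, the admissible function $\hat u(x/\kappa)\wedge u(t_n,x)$ equals $\hat u(x/\kappa)$ in $B\setminus B_R$. Consequently $\frac12\kappa^{N-2}A+\kappa^NP\ge-C$, and so
\[
\tfrac12A+P\ge-C-CA/r_n .
\]
By \eqref{rot}, $|\nabla u|\le-2\partial_ru$ for $|x|\ge2R$. Integration along rays gives
\[
A\le C+C\big(M-\ell+o(1)\big)r_n^{N-1}.
\]
The part of $B'$ where $u(t_n,\cdot)\le\ell$ contributes at most $CW(\ell)r_n^{N-1}$ to $P$. Subtracting the energy on $\{u(t_n)>\ell\}$ from \eqref{en}, we obtain
\begin{equation}\label{In}
\begin{split}
I_n&:=\int_{\{\gamma<u(t_n)\le\ell\}}\Big(\frac12|\nabla u|^2+W(u)\Big)dx\\
&\le C+C\big(M-\ell+o(1)\big)r_n^{N-2}+CW(\ell)r_n^{N-1}.
\end{split}
\end{equation}

{\it Step 3. Completion of the proof.} On each ray, $u(t_n,\cdot)$ descends from $\ell$ to $\gamma$ outside $B_{r_n}$. Thus $I_n\ge c_Nr_n^{N-1}\int_\gamma^\ell\sqrt{2W}$, and \eqref{In} yields $\int_\gamma^\ell\sqrt{2W}\le CW(\ell)$. Letting $\ell\to M$ we find $W\equiv0$, and so $f\equiv0$, on $[\gamma,M]$.

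If $N\ge3$, the capacity of $B_{r_n}$ gives $I_n\ge c_N(\ell-\gamma)^2r_n^{N-2}$. Then \eqref{In} yields $(\ell-\gamma)^2\le C(M-\ell)$, which is false for $\ell$ near $M$.
\end{proof}

\section{Ordered families and the linearized equation}

\subsection{A strict lower solution}
Consider uniformly bounded solutions $U^s$, $0<s<\varepsilon$, of \eqref{weak} such that
\begin{equation}\label{thick}
U^{s'}(t,x)\ge U^s(t,x+y)\quad\mbox{whenever }|y|\le s'-s .
\end{equation}

\begin{lem}\label{lem:psi}
For almost every $s$, the solution $U=U^s$ has the following property.
\begin{itemize}
\item[\rm(S)] On $\{U>0,\ t>0\}$ there are functions $a$ and $\psi$, with $|a|\le L$ and $\psi\in W^{1,2}_{p,loc}$ for all $p<\infty$, such that
\begin{gather*}
\psi_t=\Delta\psi+a\psi,\qquad\nabla(f(U))=a\nabla U,\qquad\psi\ge\sqrt2\,|\nabla U|,\\
\iint\psi\,(1+t+|x|)^{-N-2}\,dx\,dt<\infty .
\end{gather*}
Moreover $a=0$ wherever $U$ lies in the interior of $f^{-1}(0)$.
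\end{itemize}
If all the $U^s$ are independent of $t$, so are $a$ and $\psi$.
\end{lem}

\begin{proof}
Let $s$ be a point of differentiability of the monotone function $s\mapsto\iint U^s(1+t+|x|)^{-N-2}$. The quotients $\psi_h=(U^{s+h}-U)/h\ge0$ are bounded in the weighted $L^1$ space as $h\downarrow0$. In $\{U>0\}$ they solve $\partial_t\psi_h=\Delta\psi_h+a_h\psi_h$, where
\[
a_h=\int_0^1f'(U+\tau h\psi_h)\,d\tau
\]
and $f'$ is taken to be $0$ where it does not exist. By interior estimates, along a sequence $h\to0$ the functions $\psi_h$ and $\nabla\psi_h$ converge locally uniformly, and $a_h\to a$ weakly-$*$. By \eqref{thick}, $\lim\psi_h\ge|\nabla U|$. The chain rule gives
\[
a_h\nabla U=\nabla\int_0^1f(U+\tau h\psi_h)\,d\tau+O(h),
\]
so $a\nabla U=\nabla(f(U))$. Take $\psi=\sqrt2\lim\psi_h$.
\end{proof}

Let $U$ satisfy (S) and \eqref{rot}, and define
\[
V:=\big(\nabla U,\ R^{-1}x\wedge\nabla U\big).
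\]
Then $|\nabla U|\le|V|\le\sqrt2|\nabla U|\le\psi$. It is classical that $|\nabla U|$ is a lower solution of the linearized equation, with a gain given by the curvature of the level sets \cite{SZ}. That gain vanishes where the level sets are flat. Including the rotations makes it positive everywhere.

\begin{lem}\label{lem:V}
In the sense of distributions on $\{U>0\}$,
\begin{equation}\label{gain}
(\partial_t-\Delta-a)|V|\le-b|V|,\qquad b(x):=\frac1{2(R^2+|x|^2)} .
\end{equation}
\end{lem}

\begin{proof}
Translations and rotations commute with $\Delta$, so $V_t=\Delta V+aV$. Where $V\ne0$, put $\omega=V/|V|$. Then
\[
(\partial_t-\Delta-a)|V|=-|V||\nabla\omega|^2 .
\]
Write $\omega=(\nu,\Theta)$, so that $R\Theta=x\wedge\nu$ and $|\nu|^2\ge\frac12$. At a given point choose a unit vector $e\perp\nu$. Then $e\wedge\nu=R\,\partial_e\Theta-x\wedge\partial_e\nu$, and therefore
\[
2^{-1/2}\le|e\wedge\nu|\le R|\partial_e\Theta|+|x||\partial_e\nu|\le(R^2+|x|^2)^{1/2}|\nabla\omega| .
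\]
This proves \eqref{gain} on $\{V\ne0\}$. Kato's inequality extends it across the zeros of $V$.
\end{proof}

\subsection{Stationary solutions}
The following Liouville theorem uses the quotient method of \cite{BCN}.

\begin{prop}\label{prop:liou}
A bounded positive stationary solution that satisfies \eqref{rot} and {\rm(S)}, with $a$ and $\psi$ independent of $t$, is constant.
\end{prop}

\begin{proof}
If $\psi\equiv0$ there is nothing to prove. Otherwise $\psi>0$, and $\zeta:=|V|/\psi\le1$ satisfies ${\rm div}(\psi^2\nabla\zeta)\ge b\psi^2\zeta$ by \eqref{gain}. Testing with $\zeta^{2k-1}\eta^2$, where $k\ge1$ and $\eta$ has compact support, and using Young's inequality, we get
\[
\int b\,\psi^2\zeta^{2k}\eta^2\le\frac1{2k-1}\int\psi^2\zeta^{2k}|\nabla\eta|^2 .
\]
Since $\psi^2\zeta^{2k}\le|V|^2$ is bounded, we may take $\eta=(R^2+|x|^2)^{-N/2}$, for which $|\nabla\eta|^2\le2N^2b\,\eta^2$. Choosing $2k-1>2N^2$ gives $\zeta\equiv0$.
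\end{proof}

\subsection{An interval of zeros in the plane}
Next we treat the second alternative of Proposition \ref{prop:const}. This subsection is needed only for Theorem \ref{thm:sharp}.

\begin{prop}\label{prop:plane}
Let $N=2$, and let $u$ be a bounded solution with $m(u)=M(u)=\theta>\gamma=\gamma(u)$ and $f\equiv0$ on $[\gamma,\theta]$. Suppose that $\gamma=0$, or that $f\ge0$ in a left neighborhood of $\gamma$. Then $u$ does not satisfy {\rm(S)}.
\end{prop}

\begin{proof}
Suppose that it does. We will show that \eqref{gain} makes $\psi$ grow too fast.

{\it Step 1. If $t_n\to\infty$, $u(t_n,x_n)\to\ell\in(\gamma,\theta)$ and $r_n=|x_n|$, then $r_n\to\infty$ and
\[
u_n(s,y):=u(t_n+r_n^2s,r_ny)\to\ell\quad\mbox{locally uniformly in }\R\times(\R^2\setminus\{0\}).
\]}
Indeed, $r_n\to\infty$ because $u\to\theta$, and $r_n^2=o(t_n)$ by \eqref{decay}. Lemma \ref{lem:linear}(ii) gives $u_n\ge\gamma-o(1)$ locally uniformly. By \eqref{mono} and Helly's theorem, a subsequence of $u_n(0,\cdot)$ converges in $L^2_{loc}$ to some $Y$ with $\gamma\le Y\le\theta$. For $N=2$ the integral in \eqref{diss} is scale invariant, so $u_n(s,\cdot)\to Y$ in $L^2_{loc}$, locally uniformly in $s$.

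Let $\ell'\in(\gamma,\theta)$. On any bounded set and for large $n$ we have $f(u_n)\ge0$ where $u_n\le\ell'$, and hence
\[
\partial_s\big(u_n\wedge\ell'+\lambda{\bf 1}_{\{u_n>0\}}\big)\ge\Delta(u_n\wedge\ell').
\]
The function differentiated on the left is bounded. Averaging over $|s|\le S$, and letting $n\to\infty$ and then $S\to\infty$, we see that $Y\wedge\ell'$ is superharmonic in $\R^2$. Being bounded, it is constant. So $Y$ is constant. By \eqref{mono} the convergence is locally uniform for $y\ne0$, and thus $Y=\ell$.

From now on we fix $\ell$ and $\eta>0$ with $[\ell-2\eta,\ell+2\eta]\subset(\gamma,\theta)$. We write
\[
Q(t,x):=[t-4|x|^2,t]\times\overline B_{2|x|},\qquad l(t,x):=u(t-|x|^2,x).
\]

{\it Step 2. There are $\kappa,T_0>0$ with the following property. If $t-4|x|^2\ge T_0$, $|l(t,x)-\ell|\le\eta$, and $\psi\ge\beta|\nabla u|$ in $Q(t,x)\cap\{u>0\}$ for some $\beta>0$, then}
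\[
\Phi(t,x):=|x|\,\psi(t,x)/\beta\ge\kappa .
\]
Let $\Lambda\ge2$ be an absolute constant to be chosen, put $\varrho=|x|$, and assume only that $|l(t,x)-\ell|\le2\eta$. By Step 1, if $T_0$ is large then $\varrho\ge1$ and $\gamma<u<\theta$ on
\[
[t-4\varrho^2,t]\times\{\varrho/(4\Lambda)\le|y|\le4\varrho\}.
\]
On this set both $u$ and $\psi$ solve the heat equation.

Let $(t',x')$ be a minimum point of $\psi$ on $[t-2\varrho^2,t-\varrho^2]\times\{|y|=\varrho/\Lambda\}$. Let $H=\log(2\varrho/|y|)/\log(2\Lambda)$ in the annulus $\varrho/\Lambda<|y|<2\varrho$, and $H=0$ elsewhere. Comparison in this annulus gives
\[
\psi(t-\varrho^2,x)\ge\psi(t',x')\,\big(H-e^{\varrho^2\Delta}H\big)(x)\ge\psi(t',x')\,\frac{\log2-\frac12}{\log(2\Lambda)},
\]
because $\int H\le2\pi\varrho^2/\log(2\Lambda)$. By Harnack's inequality, $\psi(t',x')\le C_0\log(2\Lambda)\psi(t,x)$ with $C_0$ absolute. We fix $\Lambda$ so large that this implies
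\[
\Phi(t',x')\le\tfrac12\Phi(t,x).
\]

Harnack's inequality also gives $|\nabla u|\le\psi/\beta\le C\Phi(t,x)/\varrho$ on
\[
[t-\tfrac72\varrho^2,t-\tfrac12\varrho^2]\times\{\varrho/(2\Lambda)\le|y|\le2\varrho\}.
\]
By interior estimates, $|u_t|\le C\Phi(t,x)/\varrho^2$ on $[t-3\varrho^2,t-\varrho^2]\times\{\varrho/\Lambda\le|y|\le\varrho\}$. Hence
\[
|l(t',x')-l(t,x)|\le C_1\Phi(t,x).
\]
Finally $Q(t',x')\subset Q(t,x)$. So if initially $|l-\ell|\le\eta$ and $\Phi<\kappa:=\eta/(2C_1)$, the passage from $(t,x)$ to $(t',x')$ can be repeated indefinitely. The radii then tend to zero, contradicting $\varrho\ge1$.

{\it Step 3. Choice of a long cylinder.} Let
\[
\alpha_k=2^{-k}\|(u(2^k)-\gamma)_+\|^2,\qquad D_k=\int_{2^k}^{2^{k+1}}\|\partial_t(u-\gamma)_+\|^2dt .
\]
Then $\sum D_k<\infty$ and $\sqrt{2\alpha_{k+1}}\le\sqrt{\alpha_k}+\sqrt{D_k}$, so $\sum\alpha_k<\infty$. We let $k\to\infty$ along a subsequence for which $k(\alpha_k+D_k)\to0$.

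Put $T=2^k$, choose $x_k$ with $u(T,x_k)=\ell$, and put $r=|x_k|$. Then $r\to\infty$, and $r^2\le CT\alpha_k$ by \eqref{mono}. Hence
\[
T':=T+24r^2\log T\le2T
\]
for large $k$. For $T\le t\le T'$,
\[
\|(u(t)-\gamma)_+-(u(T)-\gamma)_+\|^2\le24r^2D_k\log T=o(r^2).
\]
Together with Step 1 and \eqref{mono}, this shows that $u\to\ell$ uniformly on $[T-2r^2,T']\times\{r/4\le|x|\le2r\}$. There $u$ and $\psi$ solve the heat equation. In particular
\begin{equation}\label{small}
|V|\le\sqrt2|\nabla u|=o(1/r)\quad\mbox{on }[T,T']\times\partial B_r .
\end{equation}
Also $u>0$ on $[T-2r^2,T']\times\overline B_r$, by \eqref{mono}.

{\it Step 4. Growth of $\psi$.} Let $\beta(t)=\exp\big((t-T)_+/(4r^2)\big)$. We claim that for large $k$
\begin{equation}\label{grow}
\psi\ge\beta(t)|V|\quad\mbox{on }[T-2r^2,T']\times\overline B_r .
\end{equation}
This is true for $t\le T$. Assume it up to a time $t_*\ge T$, and let $t_*\le t\le(t_*+r^2)\wedge T'$. Apply Step 2 at $(t-r^2,x_1)$, where $|x_1|=r/2$, with $\beta=\beta(t-2r^2)$. Harnack's inequality then gives
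\begin{equation}\label{low}
\psi(t,x)\ge c\,\beta(t)/r\quad\mbox{for }r/2\le|x|\le r,
\end{equation}
with $c>0$ independent of $k$ and $t$. By \eqref{small}, the inequality \eqref{grow} holds on $\partial B_r$ for these $t$. Since $b\ge1/(4r^2)$ in $B_r$, Lemma \ref{lem:V} shows that $\beta(t)|V|$ is a lower solution of the equation for $\psi$. So \eqref{grow} extends up to $(t_*+r^2)\wedge T'$, and the claim follows by induction.

Thus \eqref{low} holds on $[T,T']$. As $\beta(T')=T^6$, the integral of $\psi\,(1+t+|x|)^{-4}$ over $[T'-r^2,T']\times B_r$ is at least $c'T^2$. This contradicts (S).
\end{proof}

\section{Separation of ordered solutions and sharp thresholds}

For $\phi\in\mathscr X$ and $s\ge0$, define
\[
\phi^s(x):=\max_{|y|\le s}\phi(x+y).
\]
Then $\phi^s\in\mathscr X$ and $(\phi^s)^{s'}=\phi^{s+s'}$. By (P2), the solutions $u^s$ with data $\phi^s$ and a fixed $\mu$ satisfy \eqref{thick}.

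\subsection{Strict comparison}
We first fit such a family between any two ordered solutions. The idea of comparing with small translates comes from \cite{DM,DL}.

\begin{lem}\label{lem:strict}
In the setting of Theorem \ref{thm:sep}, suppose that $M(u)>0$. Then there are $t_0,t_1\ge0$ and $\varepsilon>0$ such that the solution $u^\varepsilon$ with coefficient $\mu$ and datum $u(t_0,\cdot)^\varepsilon\in\mathscr X$ satisfies $u^\varepsilon(t,\cdot)\le\tilde u(t+t_1,\cdot)$ for all $t\ge1$.
\end{lem}

\begin{proof}
Let $B_R$ contain both supports, and put $\tilde\lambda=1/\tilde\mu\le\lambda$.

\smallskip
\noindent{\bf Case 1: $\mu<\infty$.} It suffices to find $t_0$ such that $\tilde u(t_0,\cdot)>u(t_0,\cdot)$ on the compact set $\overline{\Omega(t_0)}$. Then $u(t_0,\cdot)^\varepsilon\le\tilde u(t_0,\cdot)$ for small $\varepsilon$, and we take $t_1=t_0$.

{\it Step 1. $\tilde u>u$ in $\Omega(t)$ for large $t$.} By Lemmas \ref{lem:refl} and \ref{lem:range}, $\Omega(t)$ is star-shaped for large $t$ and exhausts $\R^N$. If the assertion fails, the strong maximum principle gives $\tilde u=u$ on the closure of $\{u>0\}$. A point $x\notin\Omega(0)$ then satisfies $\tilde u=0$ at the last time when $u(\cdot,x)=0$, and hence at all earlier times. So $\tilde u\equiv u$. This forces $\tilde u_0=u_0$ and, since $\chi_t\not\equiv0$, also $\tilde\lambda=\lambda$. This is a contradiction.

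Let $\delta=1/(8N+8)$. Take $t_0$ so large that Step 1 applies for $t\ge t_0-2$ and that $|x|\ge4(R+1)/\delta$ on $\partial\Omega(t_0)$. Fix $x_0\in\partial\Omega(t_0)$, and for $t\le t_0$ put
\[
n=x_0/|x_0|,\qquad\varrho=(|x-x_0|^2+t_0-t)^{1/2},\qquad d=(x_0-x)\cdot n-\delta\varrho .
\]

{\it Step 2. There is $\varrho_0\in(0,1)$ such that $u>0$ on $\{d\ge0,\ 0<\varrho\le\varrho_0\}$.} Suppose that $u(t,x)=0$ at a point with $d\ge0$ and $\varrho>0$ small. Let $B$ be the ball of radius $\delta\varrho/2$ about $x_0$. For $y\in B$, the vector $e=(y-x)/|y-x|$ satisfies $e\cdot n\ge\delta/4$, and so $x\cdot e\ge R$. By Lemma \ref{lem:refl}, $u(t,\cdot)=0$ in $B$.

Hence $w=\int_0^tu$ vanishes in $B$ at time $t$. Since $u$ is continuous and $u(t_0,x_0)=0$, we have $w=o(\varrho^2)$ on $[t,t_0]\times B$. On this cylinder, \eqref{w} gives $w_t-\Delta w\le-\lambda/2$ wherever $w>0$. As in \cite{Ca}, we compare $w$ with $\lambda|y-y_0|^2/(4N)$, where $|y_0-x_0|<\delta\varrho/4$, and get $w(t_0,y_0)=0$. So $u(t_0,\cdot)=0$ near $x_0$, which contradicts $x_0\in\partial\Omega(t_0)$.

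{\it Step 3. $\tilde u(t_0,x_0)>0$.} Let $\tilde w=\int_0^t\tilde u$. Near $(t_0,x_0)$ and within $\{u>0\}$, the function $z=\tilde w-w$ is positive, and \eqref{w} gives
\[
z_t-\Delta z\ge\lambda-\tilde\lambda-Lz\ge-Lz .
\]
We have $d\le\varrho$, $|\nabla d|\ge1-\delta$ and $d_t-\Delta d\le\delta(N+1)/\varrho$. After decreasing $\varrho_0$, it follows that in $\{d>0,\ \varrho<\varrho_0\}$
\[
(\partial_t-\Delta+L)d^{3/2}\le d^{-1/2}\Big(\tfrac32\delta(N+1)-\tfrac34(1-\delta)^2+L\varrho_0^2\Big)<0 .
\]
By Step 2, $z$ has a positive minimum on $\{d\ge0,\ \varrho=\varrho_0\}$. So $z\ge cd^{3/2}$ in this region, and $\tilde w(t_0,x_0-sn)\ge c's^{3/2}$ for small $s>0$.

On the other hand, $\tilde w(t_0,\cdot)$ is nonnegative and of class $C^{1,3/4}$, by \eqref{w}. If it vanished at $x_0$, it would be $O(s^{7/4})$ at $x_0-sn$. Thus $\tilde w(t_0,x_0)>0$, and so $\tilde u(t_0,x_0)>0$.

\smallskip
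\noindent{\bf Case 2: $\mu=\tilde\mu=\infty$.} Now $\tilde u_0\not\equiv u_0$, and we take $t_0=0$. Let $G_t$ be the heat kernel and $g=G_1*u_0$. The function $v=e^{Lt}u$ satisfies
\[
v(t)=G_t*u_0+\int_0^tG_{t-s}*S(s)\,ds,\qquad0\le S\le2Lv ,
\]
and $G_{1-s}*v(s)\le v(1)\le e^{2L}g$ for $s<1$. For $0<\delta<\frac12$ we have
\[
G_{1+\delta}(y)\ge\Big(1+\frac{\delta|y|^2}8-\frac{N\delta}2\Big)G_1(y),\qquad
G_{\tau+\delta}\ge\Big(1-\frac{N\delta}{2(\tau+\delta)}\Big)G_\tau .
\]
Hence $v(1+\delta)-e^{L\delta}v(1)\ge\big(\delta|x|^2/16-C\delta|\log\delta|\big)g$. Moreover,
\[
e^{L(1+\delta)}(\tilde u-u)(1+\delta)\ge G_{1+\delta}*(\tilde u_0-u_0)\ge ce^{-R|x|}g .
\]
Adding these inequalities, we obtain
\[
e^{L(1+\delta)}\big(\tilde u(1+\delta,x)-u(1,x)\big)\ge\Big(ce^{-R|x|}+\frac{\delta|x|^2}{16}-C\delta|\log\delta|\Big)g(x).
\]
For small $\delta$ the bracket is positive for all $x$: use the second term if $|x|^2\ge16C|\log\delta|$, and the first otherwise. Fix such a $\delta$. For large $|x|$ and all $\varepsilon\le1$,
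\[
u^\varepsilon(1,x)\le Ce^{-(|x|-R-1)^2/4}\le ce^{-(|x|+R)^2/(4+4\delta)}\le\tilde u(1+\delta,x).
\]
Since $u^\varepsilon(1,\cdot)\to u(1,\cdot)$ uniformly as $\varepsilon\to0$, we get $u^\varepsilon(1,\cdot)\le\tilde u(1+\delta,\cdot)$ for small $\varepsilon$. Take $t_1=\delta$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:sep}, \ref{thm:conv} and \ref{thm:sharp}}

\begin{lem}\label{lem:jump}
Let $u^s$ be the solutions with data $\phi^s$. If $u^\varepsilon$ is bounded for some $\varepsilon>0$, then $\Gamma(M(u^0))\le\gamma(u^\varepsilon)$.
\end{lem}

\begin{proof}
We may assume $M:=M(u^0)>0$. Choose $t_n\to\infty$ such that $\max u^0(t_n,\cdot)\to M$, and such that $u^s(t_n,\cdot)$ converges to a limit profile $\varphi_s$ for every rational $s\in[0,\varepsilon)$. These profiles are stationary, and $\max\varphi_0=M$ by Lemma \ref{lem:refl}.

For real $s\in(0,\varepsilon)$ put $U^s=\inf_{s'>s}\varphi_{s'}$. These are positive stationary solutions satisfying \eqref{thick}, and \eqref{rot} with a common $R$. By Lemma \ref{lem:psi} and Proposition \ref{prop:liou}, some $U^s$ is constant. This constant is at least $\max\varphi_0$. Hence $\varphi_{s'}\ge M$ for some $s'<\varepsilon$, and Lemma \ref{lem:min}(ii) gives $\Gamma(M)\le\gamma(u^{s'})\le\gamma(u^\varepsilon)$.
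\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:sep}.}
If $M(u)=0$, take $\theta=0$. Otherwise let $t_0,\varepsilon$ be as in Lemma \ref{lem:strict}, and let $u^s$, $0\le s\le\varepsilon$, be the solutions with coefficient $\mu$ and data $u(t_0,\cdot)^s$. They are uniformly bounded, and
\begin{equation}\label{between}
M(u)\le M(u^s),\qquad m(u^s)\le m(\tilde u),\qquad\gamma_s:=\gamma(u^s)\le\gamma(\tilde u).
\end{equation}
By Lemma \ref{lem:jump},
\[
\gamma_s\le\Gamma(M(u^s))\le\gamma_{s'}\quad\mbox{for }s<s'.
\]
By Lemma \ref{lem:psi}, we can choose a continuity point $s\in(0,\varepsilon)$ of the monotone function $\gamma_s$ at which $u^s$ satisfies (S). Then $\Gamma(M(u^s))=\gamma_s$. By Proposition \ref{prop:const}, $\theta:=M(u^s)$ equals $m(u^s)$ and is a zero of $f$. The theorem follows from \eqref{between}. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm:conv}.}
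By Theorem \ref{thm:sep}, the open intervals $(m(u_\sigma),M(u_\sigma))$ are pairwise disjoint. So all but countably many of them are empty. For such $\sigma$ the solution converges to a constant, which is stationary. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm:sharp}.}
We return to the proof of Theorem \ref{thm:sep} and suppose that $\theta>\gamma_s$. By Proposition \ref{prop:const}, $N=2$ and $f\equiv0$ on $[\gamma_s,\theta]$. By Proposition \ref{prop:plane}, $\gamma_s>0$ and $f$ takes negative values in every left neighborhood of $\gamma_s$. It also takes positive values there, since $F<F(\gamma_s)$ on $[0,\gamma_s)$. So \eqref{H} fails. In view of \eqref{between}, we have shown that
\[
M(u)\le\gamma(\tilde u)\quad\mbox{if $N\ge3$, or \eqref{H} holds, or $\gamma(\tilde u)=0$.}
\]
The first two cases give (ii). The third gives (i), with $\sigma^*=\sup\{\sigma:\gamma(u_\sigma)=0\}$, or $\sigma^*=\inf I$ if this set is empty. \hfill$\Box$

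\section{Semi-waves and the speed of the free boundary}

In this section $\mu<\infty$, $u$ is a bounded solution and $\gamma=\gamma(u)$.

\subsection{The fastest semi-wave}
For $c>0$ let $q_c$ solve
\[
q''-cq'+f(q)=0,\qquad q(0)=0,\quad q'(0)=\lambda c .
\]
Let $[0,Z_c)$ be the maximal interval on which $q_c'>0$, and put $b(c):=q_c(Z_c-)\in(0,\infty]$. By continuous dependence, $b$ is lower semicontinuous. Writing $q_c'=P_c(q_c)$, we have
\begin{equation}\label{P}
P_c(q)^2=\lambda^2c^2+2c\int_0^qP_c-2F(q)\quad\mbox{for }0\le q<b(c).
\end{equation}

Suppose that $b(c)<\infty$. Then $P_c(b(c)-)=0$, and there are two possibilities. Either $Z_c<\infty$, $f(b(c))>0$ and $q_c$ is a finite wave, or $Z_c=\infty$, $f(b(c))=0$ and $q_c$ is a semi-wave. For $c'<c$, \eqref{P} gives $P_c^2-P_{c'}^2\ge\lambda^2(c^2-c'^2)$ as long as both functions are defined. Therefore
\begin{equation}\label{b}
b(c')<b(c),\qquad P_c(b(c'))^2\ge\lambda^2(c^2-c'^2).
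\end{equation}

\begin{lem}\label{lem:sw}
Let $\gamma>0$. Then $c^*:=\sup\{c:b(c)\le\gamma\}\in(0,\infty)$, and $q_{c^*}$ is the fastest semi-wave of height at most $\gamma$. Moreover, there are finite waves with speeds $c_n\uparrow c^*$ and heights increasing strictly to $p:=b(c^*)$.
\end{lem}

\begin{proof}
By \eqref{P}, $b(c)>\gamma$ for large $c$. If $c\le1$ and $b(c)\ge\gamma$, then \eqref{P} gives first $P_c\le C$ on $[0,\gamma)$, and then $2F(\gamma)\le\lambda^2c^2+2C\gamma c$. As $F(\gamma)>0$, this fails for small $c$. So $0<c^*<\infty$.

By \eqref{b} and lower semicontinuity, $b(c)\uparrow p\le\gamma$ as $c\uparrow c^*$. If $Z_{c^*}<\infty$, then $f(p)>0$, and so $p<\gamma$ by Lemma \ref{lem:linear}(iii). The zero of $q_{c^*}'$ is then simple, so $b$ is continuous at $c^*$. This contradicts the definition of $c^*$. Hence $q_{c^*}$ is a semi-wave. It is the fastest one by the definition of $c^*$.

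Suppose that $q_c$ is a semi-wave for all $c$ in an interval $[c_0,c^*]$ with $0<c_0<c^*$. Since $f(b(c))=0$, \eqref{P} gives
\[
P_c(q)^2\le2F(b(c))-2F(q)\le L(b(c)-q)^2 .
\]
With \eqref{b} we get $b(c)-b(c')\ge k\sqrt{c-c'}$ for $c_0\le c'<c\le c^*$ and some $k>0$. Summing over finer and finer partitions contradicts $b\le\gamma$. So finite waves occur at speeds arbitrarily close to $c^*$ from below.
\end{proof}

\subsection{Proof of Theorem \ref{thm:speed}}
The inner inclusion and the lower bound for $u$ in (i) follow from Lemmas \ref{lem:sw} and \ref{lem:linear}(i).

For the upper bounds, let $c>0$, $\gamma<\ell<b(c)$ and $T\ge1$. By \eqref{decay},
\[
u(t,x)\le\ell\quad\mbox{for }t\le T,\ \ |x|\ge\rho:=2R+C\big(T/(\ell-\gamma)^2\big)^{1/N}.
\]
Replace $f$ above $\ell$ by a Lipschitz function that is affine on $[\ell,\ell+\delta]$ and zero beyond. This does not affect $u$ in the region just described. By \eqref{P}, if $\delta$ is small, the corresponding function $q_c$ increases on all of $[0,\infty)$. Let $q_c(z_\ell)=\ell$. For any unit vector $e$, the function
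\[
q_c\big((ct+\rho+z_\ell-x\cdot e)_+\big)
\]
is a weak solution in $\{x\cdot e>\rho\}$, and it is at least $\ell$ on $\{x\cdot e=\rho\}$. By (P2) it lies above $u$ for $t\le T$. Hence
\begin{equation}\label{upper}
|x|\le cT+z_\ell+2R+C\big(T/(\ell-\gamma)^2\big)^{1/N}\quad\mbox{for all }x\in\Omega(T),
\end{equation}
where $C$ depends only on $u$.

If $\gamma>0$, we may take any $c>c^*$ in \eqref{upper}. Since $N\ge2$, this completes the proof of (i).

If $\gamma=0$, take $\ell=\lambda c/(2\sqrt L)$. By \eqref{P}, $P_c^2\ge\frac34\lambda^2c^2$ on $[0,\ell]$. So $b(c)>\ell$ and $z_\ell\le L^{-1/2}$. The choice $c=T^{(1-N)/(N+2)}$ in \eqref{upper} proves (ii). \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AW} D. G. Aronson and H. F. Weinberger, \emph{Multidimensional nonlinear diffusion arising in population genetics}, Adv. Math. 30 (1978), 33--76.

\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa 25 (1997), 69--94.

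\bibitem{BJP} J. Busca, M. A. Jendoubi and P. Pol\'a\v cik, \emph{Convergence to equilibrium for semilinear parabolic problems in $\R^N$}, Comm. Partial Differential Equations 27 (2002), 1793--1814.

\bibitem{Ca} L. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977), 155--184.

\bibitem{DiB} E. DiBenedetto, \emph{Continuity of weak solutions to certain singular parabolic equations}, Ann. Mat. Pura Appl. 130 (1982), 131--176.

\bibitem{DG} Y. Du and Z. Guo, \emph{The Stefan problem for the Fisher--KPP equation}, J. Differential Equations 253 (2012), 996--1035.

\bibitem{DuLin} Y. Du and Z. Lin, \emph{Spreading-vanishing dichotomy in the diffusive logistic model with a free boundary}, SIAM J. Math. Anal. 42 (2010), 377--405.

\bibitem{DL} Y. Du and B. Lou, \emph{Spreading and vanishing in nonlinear diffusion problems with free boundaries}, J. Eur. Math. Soc. 17 (2015), 2673--2724.

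\bibitem{DLZ1} Y. Du, B. Lou and M. Zhou, \emph{Nonlinear diffusion problems with free boundaries: convergence, transition speed, and zero number arguments}, SIAM J. Math. Anal. 47 (2015), 3555--3584.

\bibitem{DLZ2} Y. Du, B. Lou and M. Zhou, \emph{Spreading and vanishing for nonlinear Stefan problems in high space dimensions}, J. Elliptic Parabol. Equ. 2 (2016), 297--321.

\bibitem{DM} Y. Du and H. Matano, \emph{Convergence and sharp thresholds for propagation in nonlinear diffusion problems}, J. Eur. Math. Soc. 12 (2010), 279--312.

\bibitem{DMW} Y. Du, H. Matano and K. Wang, \emph{Regularity and asymptotic behavior of nonlinear Stefan problems}, Arch. Ration. Mech. Anal. 212 (2014), 957--1010.

\bibitem{DMZ} Y. Du, H. Matsuzawa and M. Zhou, \emph{Spreading speed and profile for nonlinear Stefan problems in high space dimensions}, J. Math. Pures Appl. 103 (2015), 741--787.

\bibitem{DP} Y. Du and P. Pol\'a\v cik, \emph{Locally uniform convergence to an equilibrium for nonlinear parabolic equations on $\R^N$}, Indiana Univ. Math. J. 64 (2015), 787--824.

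\bibitem{FS} M. Fila and Ph. Souplet, \emph{Existence of global solutions with slow decay and unbounded free boundary for a superlinear Stefan problem}, Interfaces Free Bound. 3 (2001), 337--344.

\bibitem{Fr} A. Friedman, \emph{The Stefan problem in several space variables}, Trans. Amer. Math. Soc. 133 (1968), 51--87.

\bibitem{H} M. W. Hirsch, \emph{Stability and convergence in strongly monotone dynamical systems}, J. Reine Angew. Math. 383 (1988), 1--53.

\bibitem{KMY} Y. Kaneko, H. Matsuzawa and Y. Yamada, \emph{Asymptotic profiles of solutions and propagating terrace for a free boundary problem of nonlinear diffusion equation with positive bistable nonlinearity}, SIAM J. Math. Anal. 52 (2020), 65--103.

\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.

\bibitem{LZ} X. Liang and Z. Zhen, \emph{Reaction-diffusion equations with a Stefan boundary condition: sharp spreading asymptotics and eventual strict convexity}, arXiv:2612.46427.

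\bibitem{MZ} C. B. Muratov and X. Zhong, \emph{Threshold phenomena for symmetric-decreasing radial solutions of reaction-diffusion equations}, Discrete Contin. Dyn. Syst. 37 (2017), 915--944.

\bibitem{P} P. Pol\'a\v cik, \emph{Threshold solutions and sharp transitions for nonautonomous parabolic equations on $\R^N$}, Arch. Ration. Mech. Anal. 199 (2011), 69--97.

\bibitem{Ro} L. Rossi, \emph{The Freidlin--G\"artner formula for general reaction terms}, Adv. Math. 317 (2017), 267--298.

\bibitem{SZ} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Ration. Mech. Anal. 141 (1998), 375--400.

\bibitem{Zh} M. Zhou, \emph{Convergence for the porous medium equation with combustion in higher dimensions}, arXiv:2607.23429.

\bibitem{Zla} A. Zlato\v s, \emph{Sharp transition between extinction and propagation of reaction}, J. Amer. Math. Soc. 19 (2006), 251--263.

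\end{thebibliography}
\end{document}
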